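\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The $\mathcal N=2$ Liouville Model on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

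\begin{document}
\maketitle

\begin{abstract}
We construct the path integral of $\mathcal N=2$ supersymmetric Liouville
theory on the Riemann sphere for every background charge $Q>2$.
The renormalised fermion determinant is positive, and the correlation functions
of real exponential fields with arbitrary windings are finite, non-zero and
M\"obius covariant under the Seiberg bounds.
Our main tool is a comparison inequality with the free field, obtained by
averaging the Nicolai map over the $R$-symmetry.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Liouville path integral entered physics through Polyakov's work on strings
\cite{Pol81}. It was given a mathematical meaning by David, Kupiainen, Rhodes
and Vargas \cite{DKRV16}, which led to proofs of the DOZZ formula \cite{KRV20}
and of the conformal bootstrap \cite{GKRV24}. The same programme has since been
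started for Toda theories \cite{CRV23} and for the $\mathbb H^3$
Wess--Zumino--Witten model \cite{GKR25}. In all of these constructions one ends
up integrating the exponential of a negative quantity against a free field, so
that stability is automatic.

This is no longer so for the $\mathcal N=2$ supersymmetric model, which appears
in non-critical superstring theory \cite{KS90} and is the mirror of the
supersymmetric two-dimensional black hole \cite{HK01}. Its fields are a complex
boson $\Phi=X+iY$, with $Y$ defined modulo $2\pi/\gamma$, and a Dirac fermion.
Its formal action is
\begin{equation}\label{e:action}
\frac1\pi\int\big(|\db\Phi|^2+Q^2|m|^2\big)
+\int\bar\psi\begin{pmatrix}\db&-\bar m\\-m&\partial\end{pmatrix}\psi\;,
\qquad m=\mu e^{\gamma\Phi}\;,\quad Q=\frac1\gamma\;.
\end{equation}
The field $X$ carries the background charge $Q$, and the predicted central
charge is $3+6Q^2$. The correlation functions have been studied by analytic
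continuation and duality arguments, see \cite{Hos06} and the recent articles
\cite{MZ26,Tu26}. We are not aware of a rigorous construction of the path
integral for any value of $\gamma$. In this article we give one for all
$\gamma\in(0,\frac12)$.

\subsection{Supersymmetry and Stability}

Integrating out the fermions in \eqref{e:action} produces a determinant whose
logarithm diverges like a power of the cut-off. This divergence cancels against
that of the potential $|m|^2$, and the remaining effective action has no sign.
Since $m$ is complex, it is not even clear that the determinant is positive.
Finally, the integral over the zero mode of $X$ has an exponentially growing
weight, which the interaction has to overcome.

Renormalised determinants go back to Seiler's treatment of the Yukawa model
\cite{Sei75}, and the analogue of \eqref{e:action} with a polynomial
superpotential was constructed on a cylinder by Jaffe, Lesniewski and Weitsman
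\cite{JLW88}. There the fermion mass has moments of all orders, while here it is
a complex multiplicative chaos \cite{LRV15}.

We use the observation of Nicolai \cite{Nic80} and Parisi--Sourlas \cite{PS82}
that the determinant is formally the Jacobian of
$\Phi\mapsto\db\Phi-Q\bar m$. Our argument then has three steps.
\begin{itemize}
\item On the plane, this map is injective once it is normalised at infinity. For
function-valued masses this follows from the similarity principle of Bers and
Vekua \cite{Ber53,Vek62}, see \cite{NRT20} for masses in $L^2$. We check that it
persists in a Besov space containing $m$.
\item The change of variables leaves behind an unwanted term, linear in $m$.
Averaging over the symmetry $Y\mapsto Y+\text{const}$ removes it. The same
average lets us control holomorphic functions of $\Phi$ by their free moments.
\item The identity $e^{\gamma\Phi}e^{-\gamma\Phi}=1$ is holomorphic and needs no
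renormalisation. It prevents the phase of $m$ from compensating for a large zero
mode, and this gives faster than exponential decay.
\end{itemize}

\subsection{Overview of Main Results}

\subsubsection{The Interacting Density}

Let $\nu$ be a probability measure on $\C$ with smooth compactly supported
density, and set $\ell_\nu=\nu*\log|\cdot|$. We write $\Phi^\nu=X^\nu+iY^\nu$,
where $X^\nu$ and $Y^\nu$ are independent free fields with covariance
\[
G^\nu(x,y)=-\log|x-y|+\ell_\nu(x)+\ell_\nu(y)-\nu(\ell_\nu)\;,
\]
so that $\nu(\Phi^\nu)=0$. Let $\PP$ be the $\sigma$-finite law of
$\Phi=c+it+\Phi^\nu$, where $c$ is distributed according to Lebesgue measure and
$t$ is uniform modulo $2\pi/\gamma$. All observables are understood to be
$2\pi i/\gamma$-periodic. Since $\Phi^\nu-\nu'(\Phi^\nu)$ has the law of
$\Phi^{\nu'}$, the measure $\PP$ does not depend on $\nu$.

Fix a smooth radial probability density $\rho$ supported in $\{|x|\le\frac12\}$,
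and set $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$ and $\Phi_\eps=\rho_\eps*\Phi$.
We write $\cC=\db^{-1}$ for convolution with $1/(\pi x)$, and $\cC_\eps$ for
convolution with $S_\eps=\rho_\eps*\rho_\eps*1/(\pi x)$. Replacing $\mu$ by a
weight $f\in C_c^\infty(\C)$ and mollifying all fields in the same way, as in
the supersymmetric momentum cut-off of \cite{KS10}, gives the density
\begin{equation}\label{e:Weps}
W_\eps(f)=\det\big(1+\bar m_\eps\cC_\eps^*m_\eps\cC_\eps\big)
\exp\Big(-\frac{Q^2}{\pi}\|\rho_\eps*m_\eps\|_{L^2}^2\Big)\;,
\qquad m_\eps=m_\eps(f)=fe^{\gamma\Phi_\eps}\;.
\end{equation}
The determinant is taken on $L^2$ of any disc containing the support of $f$.
No counterterm has been added. Vertex operators will make $f$ singular, so we
need a larger class of weights.

\begin{definition}\label{d:adm}
A function $f$ is \emph{admissible} if there are a finite non-empty set
$Z\subset\C$ and $\beta\in(0,1]$ such that $f$ is smooth on $\C\setminus Z$ and,
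for every multi-index $\alpha$,
\[
|\partial^\alpha f|\le C_\alpha\,d^{-|\alpha|}\big(d^{\beta-1}\wedge d^{-2}\big)\;,
\qquad d=\operatorname{dist}(\cdot,Z)\;.
\]
We say that $f_n\to f$ \emph{admissibly} if these bounds hold with the same
$Z,\beta,C_\alpha$ for all $n$, and $f_n\to f$ locally uniformly on
$\C\setminus Z$.
\end{definition}

\begin{theorem}\label{t:density}
Let $\gamma\in(0,\frac12)$.
\begin{enumerate}
\item For $f\in C_c^\infty(\C)$, both $m_\eps(f)$ and $W_\eps(f)$ converge in
measure, to limits $m(f)$ and $W(f)$ that do not depend on $\rho$. The map
$f\mapsto W(f)$ has a unique extension to admissible weights under which
admissible convergence implies convergence in measure.
\item For every admissible $f$, one has $W(f)>0$ almost everywhere.
\item For $f\in C_c^\infty(\C)$, set $u=Q\,\cC\,\overline{m(f)}$ and
$L=\frac{2Q^2}{\pi}\Re\int m(\db f)$. Then, for every measurable $F\ge0$,
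\begin{equation}\label{e:nicolai}
\int F(\Phi-u)\,e^{-L}\,W(f)\,d\PP\le\int F\,d\PP\;.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
The first statement is proved in Section~\ref{s:stoch}, and the other two in
Proposition~\ref{p:nicolai}.
\end{proof}

Since $\db\Phi^\nu$ is a white noise, \eqref{e:nicolai} compares the law of
$\db\Phi-Q\bar m$ with that of white noise. This is the form in which
supersymmetry enters our estimates.

\subsubsection{Correlation Functions}

Let $z_1,z_2,\dots$ be finitely many distinct points of $\C$, with charges
$a_j<Q$ and windings $n_j\in\Z$ satisfying $\sum_jn_j=0$. The vertex operator
$V_{a,n}(z)$ inserts $e^{aX(z)}$ and makes $\gamma Y$ wind $n$ times around $z$.
Set $s=\sum_ja_j-2Q$ and
\[
f_\nu(x)=e^{\gamma s\ell_\nu(x)}\prod_j|x-z_j|^{-\gamma a_j}
\Big(\frac{x-z_j}{|x-z_j|}\Big)^{n_j}\;.
\]
This weight is admissible because $\gamma a_j<1$ and $\gamma Q=1$. As in
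\cite{DKRV16}, one places the charge $-2Q$ at infinity and absorbs the insertions
into a shift of the field. This leads to the definition
\begin{equation}\label{e:corr}
\Big\langle\prod_jV_{a_j,n_j}(z_j)\Big\rangle_\mu
=\prod_{j<k}|z_j-z_k|^{Q^2n_jn_k-a_ja_k}\;
e^{\frac12s^2\nu(\ell_\nu)}\int e^{s\nu(X)}\,W(\mu f_\nu)\,d\PP\;,
\end{equation}
which a priori takes values in $(0,\infty]$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $\gamma\in(0,\frac12)$, $\mu>0$, and $a_j<Q$ for all $j$. Then
\eqref{e:corr} does not depend on $\nu$, and it is finite if and only if
$\sum_ja_j>2Q$. In that case it is strictly positive and proportional to
$\mu^{-Qs}$. Moreover, for every M\"obius map $M$ which is finite at the $z_j$,
\[
\Big\langle\prod_jV_{a_j,n_j}(Mz_j)\Big\rangle_\mu
=\prod_j|M'(z_j)|^{-2\Delta_j}\Big\langle\prod_jV_{a_j,n_j}(z_j)\Big\rangle_\mu\;,
\qquad\Delta_j=\frac{a_j(2Q-a_j)+Q^2n_j^2}{4}\;.
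\]
\end{theorem}

\begin{proof}
See Section~\ref{s:proof}. The key estimate is Proposition~\ref{p:decay}.
\end{proof}

In particular, normalising the integrand in \eqref{e:corr} gives a probability
measure on fields. The $\Delta_j$ are the predicted weights of the
Neveu--Schwarz primaries in \cite[Eq.~2.21]{Hos06}, where the level is
$k=\gamma^2$ and the labels are $j=-\gamma a/2$ and $\bar m=-m=n/2$.

\begin{remark}
The model is expected to exist for all $\gamma>0$, but we only treat
$\gamma<\frac12$. At $\gamma=\frac12$ the variance integral in
Proposition~\ref{p:T} diverges, and we do not expect a density with respect to
the free field beyond this point. We also do not treat insertions of fermions or
of $e^{iqY}$, the superconformal Ward identities, or the predicted formula for
the three-point function. Finally, the cut-offs are removed in the density, and
we do not claim that this limit commutes with the integral in \eqref{e:corr}.
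\end{remark}

\subsection{Notations and Conventions}

Convergence in measure means convergence in $\PP$-measure on every set of finite
measure. We write for example $W(f;\Phi)$ when we need to display the field.
With $\langle x\rangle=(1+|x|^2)^{1/2}$, fields take values in
$\cX=\{\Phi:\langle x\rangle^{-2}\Phi\in H^{-1}\}$. The Cameron--Martin space of
$\Phi^\nu$ is the real Hilbert space
\[
\cH=\{h:\nabla h\in L^2,\ \nu(h)=0\}\;,\qquad
\|h\|_\cH^2=\frac1{2\pi}\int|\nabla h|^2=\frac2\pi\int|\db h|^2\;.
\]
We denote the Schatten classes by $\mathfrak S_p$, and recall that the
regularised determinant $K\mapsto\det_2(1+K)$ is continuous on $\mathfrak S_2$
\cite[Chapter~9]{Sim05}. Littlewood--Paley blocks are denoted by $\Pi_j$,
$j\ge0$. For $\kappa\in(0,\frac12)$ we use the Besov spaces
\[
\cM_\kappa=B^{\kappa-1/2}_{4,4}(\C)\;,\qquad\cU_\kappa=B^{\kappa+1/2}_{4,4}(\C)\;,
\]
whose properties are collected in Appendix~\ref{s:besov}. Throughout, we fix
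$\gamma<\frac12$ and $0<\kappa<\frac12-2\gamma^2$, and we usually drop the index
$\kappa$.

\section{Dirac Operators with Rough Masses}

This section is deterministic and applies to every $\kappa\in(0,\frac12)$.
We fix a disc $D$, on which constants may depend.

\subsection{The Regularised Determinant}

Write $\cC=|\nabla|^{-1/2}U|\nabla|^{-1/2}$, where $U$ is the bounded Fourier
multiplier $2|p|/(ip)$ with $p=p_1+ip_2$. We set
\[
A(m)=|\nabla|^{-1/2}\,m\,|\nabla|^{-1/2}\;,\qquad K(m)=UA(m)^*U^*A(m)\;.
\]
We define $U_\eps$ and $K_\eps(m)$ in the same way from $\cC_\eps$.

\begin{lemma}\label{l:schatten}
If $m\in\cM$ is supported in $D$, then
$\|A(m)\|_{\mathfrak S_4}\lesssim\|m\|_\cM$. If moreover $m_\eps\to m$ in $\cM$
with supports in $D$, then $K_\eps(m_\eps)\to K(m)$ in $\mathfrak S_2$.
\end{lemma}

\begin{proof}
Let $P_k$, $k\ge0$, be the sharp dyadic Fourier projections. The operator
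$P_k(\Pi_jm)P_l$ vanishes unless $k\vee l\ge j-C$. By the Kato--Seiler--Simon
inequality $\|g(x)h(p)\|_{\mathfrak S_4}\lesssim\|g\|_{L^4}\|h\|_{L^4}$
\cite[Theorem~4.1]{Sim05}, its $\mathfrak S_4$-norm is at most of order
$2^{(k\wedge l)/2}\|\Pi_jm\|_{L^4}$. Hence
\[
\big\|\langle\nabla\rangle^{-1/2}m\langle\nabla\rangle^{-1/2}\big\|_{\mathfrak S_4}
\lesssim\sum_j(1+j)2^{-j/2}\|\Pi_jm\|_{L^4}\lesssim\|m\|_\cM\;.
\]
Now write $m=\chi m\chi$ with $\chi\in C_c^\infty$. The operator
$\langle\nabla\rangle^{1/2}\chi|\nabla|^{-1/2}$ is bounded since
$\dot H^{1/2}\subset H^{1/2}_{\rm loc}$, which proves the first claim. The second
follows from H\"older's inequality, because $U_\eps$ and $U_\eps^*$ are uniformly
bounded and converge strongly.
\end{proof}

For $m\in C_c^\infty(D)$, a cyclic permutation shows that $K_\eps(m)$ and
$\bar m\cC_\eps^*m\cC_\eps$ have the same non-zero eigenvalues. Therefore
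\begin{equation}\label{e:det2}
\det(1+\bar m\cC_\eps^*m\cC_\eps)
={\det}_2(1+K_\eps(m))\,\exp\iint|S_\eps(x-y)|^2m(x)\bar m(y)\,dx\,dy\;.
\end{equation}

\begin{lemma}\label{l:detinv}
Let $M$ be a M\"obius map and let $m\in\cM$ have compact support in
$\C\setminus\{M\infty\}$. Then $\det_2(1+K(m))$ is unchanged if $m$ is replaced
by $|M'|\,m\circ M$.
\end{lemma}

\begin{proof}
By continuity we may take $m$ smooth. For $j\ge2$, letting $\eps\to0$ in
$\Tr K_\eps(m)^j$ gives the absolutely convergent integral
\[
\Tr K(m)^j=\pi^{-2j}\int\prod_{i=1}^j
\frac{m(x_i)\,\bar m(y_i)}{(x_i-y_i)(\bar x_{i+1}-\bar y_i)}\,dx_i\,dy_i\;,
\qquad x_{j+1}=x_1\;.
\]
It is invariant since $Mx-My=M'(x)^{1/2}M'(y)^{1/2}(x-y)$. These traces determine
the entire function $\zeta\mapsto\det_2(1+\zeta K(m))$.
\end{proof}

\subsection{Absence of Zero Modes}

The next proof follows Bers' reduction to a Beltrami equation \cite{Ber53}. It
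applies in our spaces because the product $\cU\times\cM\to\cM$ is continuous.

\begin{lemma}\label{l:vekua}
Let $a\in\cM$ have compact support and let $\eta\in\cU_{\rm loc}$ satisfy
$\eta=\cC(\overline{a\eta})$. Then $\eta=0$.
\end{lemma}

\begin{proof}
We first show that, near any $x_0\in\C$, either $\eta$ vanishes identically or
its zeros are isolated and have positive index. Replace $\eta$ by
$\eta(x_0+r\,\cdot)$ and $a$ by $\chi\,r\,a(x_0+r\,\cdot)$, where $\chi$ is a
cut-off equal to one on $B(0,2)$. Then $\db\eta=\overline{a\eta}$ on $B(0,2)$,
and by (B3) we can make $\|a\|_\cM$ as small as we wish.

By (B1), (B2) and a Neumann series, the equations
\[
E_1=1+\cC(\overline{aE_1})\;,\qquad E_2=i+\cC(\overline{aE_2})
\]
have solutions that are close to $1$ and $i$ in $\cU_{\rm loc}$. On $B(0,2)$ we
can thus write $\eta=\omega_1E_1+\omega_2E_2$ with real
$\omega_1,\omega_2\in\cU_{\rm loc}$. The Leibniz rule gives
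$E_1\db\omega_1+E_2\db\omega_2=0$. For $\omega=\omega_1+i\omega_2$, this reads
\[
\db\omega=\sigma\,\overline{\partial\omega}\;,\qquad
\sigma=-\chi\,\frac{E_1+iE_2}{E_1-iE_2}\;,
\]
and $\|\sigma\|_\cU$ is small.

Let $\chi_1\in C_c^\infty(B(0,2))$ be real and equal to one on $B(0,1)$. Then
$w=\db(\chi_1\omega)\in\cM$ satisfies
\[
w-\sigma\,\overline{\partial\cC w}
=\omega\,\db\chi_1-\sigma\,\overline{\omega\,\partial\chi_1}\in L^4\;.
\]
The Neumann series for this equation converges both in $\cM$ and in
$L^4\subset\cM$, so $w\in L^4$. Hence $\omega\in W^{1,4}(B(0,1))$, and
$|\db\omega|\le\frac12|\partial\omega|$ there. By the Sto\"ilow factorisation
\cite[Section~5.5]{AIM09}, $\omega$ is a holomorphic function composed with an
orientation preserving homeomorphism. Since the frame $(E_1,E_2)$ is continuous
and positively oriented, the local claim follows.

Suppose now that $\eta\neq0$. By connectedness, it does not vanish on any open
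set. Near infinity it is holomorphic and tends to zero, so its winding number
along a large circle is strictly negative. But this number is the sum of the
indices of the enclosed zeros, which is a contradiction.
\end{proof}

Mollification makes the equation non-local, so this argument no longer applies.
Its conclusion nevertheless survives on bounded sets of masses.

\begin{lemma}\label{l:uniform}
For every $R>0$ there is $\eps_0>0$ with the following property. If
$\eps<\eps_0$, $a$ is supported in $D$ with $\|a\|_\cM\le R$, and
$\eta\in\cU_{\rm loc}$ satisfies $\eta=\cC_\eps(\overline{a\eta})$, then
$\eta=0$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps_n\to0$ and corresponding $a_n$ and $\eta_n\ne0$. Let
$\chi\in C_c^\infty$ equal one near $\bar D$. Then $\chi\eta_n\neq0$, and we
normalise it in $\cU_{\kappa/2}$. By (B1), $a_n\eta_n$ is bounded in
$\cM_\kappa$, so by (B2), $\chi\eta_n$ is bounded in $\cU_\kappa$. Along a
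subsequence, $a_n\to a$ in $\cM_{\kappa/2}$ and $\chi\eta_n\to\tilde\eta\ne0$ in
$\cU_{\kappa/2}$. The function $\eta=\cC(\overline{a\tilde\eta})$ satisfies
$\chi\eta=\tilde\eta$, which contradicts Lemma~\ref{l:vekua} with $\kappa/2$ in
place of $\kappa$.
\end{proof}

\section{Stochastic Estimates}\label{s:stoch}

By \eqref{e:det2}, we have
$W_\eps(f)=\det_2(1+K_\eps(m_\eps(f)))\,e^{T_\eps(f,f)}$, where
\[
T_\eps(f,g)=\iint k_\eps(x-y)\,m_\eps(f)(x)\,\overline{m_\eps(g)(y)}\,dx\,dy\;,
\qquad k_\eps=|S_\eps|^2-\frac{Q^2}\pi\,\rho_\eps*\rho_\eps\;.
\]
Note that $k_\eps(x)=(\pi|x|)^{-2}$ for $|x|\ge\eps$. Adding a constant $\zeta$
to $\Phi$ multiplies $m_\eps$ by $e^{\gamma\zeta}$ and $T_\eps$ by
$e^{2\gamma\Re\zeta}$. It therefore suffices to prove convergence for
$\Phi=\Phi^\nu$.

\subsection{Convergence of the Mass and of the Trace}

We have $\E\,\Phi(x)\Phi(y)=0$ and $\E\,\Phi(x)\bar\Phi(y)=2G^\nu(x,y)$. In a
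moment of exponentials, each pair consisting of $e^{\gamma\Phi_\eps(x)}$ and
$e^{\gamma\bar\Phi_\delta(y)}$ thus contributes $g_{\eps\delta}(x-y)$, where
\[
g_{\eps\delta}=\exp\big(-2\gamma^2\rho_\eps*\rho_\delta*\log|\cdot|\big)\;,
\]
multiplied by smoothly converging functions of $x$ and of $y$. The other pairs
contribute nothing. By the mean value property,
$g_{\eps\delta}(x)=|x|^{-2\gamma^2}$ for $|x|\ge\eps\vee\delta$. Rescaling by
$\eps\vee\delta$ then shows that, uniformly in $\eps$ and $\delta$,
\begin{equation}\label{e:g}
|\partial^\alpha g_{\eps\delta}(x)|\lesssim|x|^{-2\gamma^2-|\alpha|}\;.
\end{equation}
We include a short proof of the following bound. See \cite{JSV19} for the Besov
regularity of complex chaos in general.

\begin{proposition}\label{p:m}
For $f\in C_c^\infty(D)$, the fields $m_\eps(f)$ converge in $\cM$, in fourth
mean, to a limit $m(f)$. Moreover $\E\|m_\eps(f)\|_\cM^4\lesssim\|f\|_\infty^4$,
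uniformly in $\eps\le1$.
\end{proposition}

\begin{proof}
For a test function $\varphi$, \eqref{e:g} and the Cauchy--Schwarz inequality
give
\[
\E\Big|\int\varphi\,m_\eps\Big|^4
\lesssim\int|\varphi f|^{\otimes4}\prod_{i,j=1}^2|x_i-y_j|^{-2\gamma^2}
\le\Big(\iint\frac{|\varphi f|(x)\,|\varphi f|(y)}{|x-y|^{4\gamma^2}}\,dx\,dy\Big)^2\;.
\]
Hence $\E|\Pi_jm_\eps(x)|^4\lesssim2^{8\gamma^2j}\langle x\rangle^{-4}\|f\|_\infty^4$.
This is integrable in $x$ and summable against $2^{(4\kappa-2)j}$, by our choice
of $\kappa$. For fixed $j$ and $x$, the sixteen moments in the expansion of
$\E|\Pi_j(m_\eps-m_\delta)(x)|^4$ have a common limit as $\eps,\delta\to0$, so
their signed sum tends to zero. We conclude by dominated convergence.
\end{proof}

\begin{proposition}\label{p:T}
For $f,g\in C_c^\infty(D)$, the variables $T_\eps(f,g)$ converge in $L^2$ to a
limit $T(f,g)$. For some $k$, one has
$\E|T_\eps(f,g)|^2\lesssim\|f\|_{C^k}^2\|g\|_{C^k}^2$, uniformly in $\eps\le1$.
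\end{proposition}

\begin{proof}
Let $G=-\rho_\eps*\rho_\eps*\log|\cdot|$. Then $|S_\eps|^2=\pi^{-2}|\nabla G|^2$
and $\Delta G=-2\pi\rho_\eps*\rho_\eps$. The coefficient of the potential in
\eqref{e:Weps} is exactly the one for which
\begin{equation}\label{e:cancel}
k_\eps\,g_{\eps\eps}=\frac{1}{4\pi^2\gamma^4}\,\Delta g_{\eps\eps}\;.
\end{equation}
It follows that $\E\,T_\eps\overline{T_\delta}$ is a constant multiple of
\[
\int\Delta g_{\eps\eps}(x_1-x_2)\,g_{\eps\delta}(x_2-x_3)\,
\Delta g_{\delta\delta}(x_3-x_4)\,g_{\eps\delta}(x_4-x_1)\prod_{i=1}^4F_i(x_i)\,dx_i\;,
\]
where the $F_i$ are $f,\bar g,g,\bar f$ multiplied by smoothly converging
functions. We may multiply each $g_{\eps\delta}$ by a fixed cut-off equal to one
near the closure of $D-D$. By \eqref{e:g}, the Fourier transforms of the
resulting functions are uniformly $O(\langle p\rangle^{2\gamma^2-2})$, and they
converge pointwise. In Fourier variables, the integrand is then bounded by a
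multiple of
\[
\|f\|_{C^k}^2\|g\|_{C^k}^2\,
\langle p_1\rangle^{2\gamma^2}\langle p_2\rangle^{2\gamma^2-2}
\langle p_3\rangle^{2\gamma^2}\langle p_4\rangle^{2\gamma^2-2}
\prod_{i=1}^3\langle p_i-p_{i+1}\rangle^{-k}\;.
\]
For large $k$, its integral is controlled by
$\int\langle p\rangle^{8\gamma^2-4}dp$, which is finite since $\gamma<\frac12$.
This proves the bound. By dominated convergence, $\E\,T_\eps\overline{T_\delta}$
has a limit as $\eps,\delta\to0$, so $T_\eps$ is Cauchy.
\end{proof}

Together with Lemma~\ref{l:schatten}, this shows that $W_\eps(f)$ converges in
measure to
\begin{equation}\label{e:W}
W(f)={\det}_2\big(1+K(m(f))\big)\,e^{T(f,f)}\;.
\end{equation}
Clearly $W(e^{i\theta}f)=W(f)$ for $\theta\in\R$. If $h$ is smooth with
$\nabla h\in L^2$, then
$m_\eps(f;\Phi+h)=m_\eps(fe^{\gamma\rho_\eps*h};\Phi)$. The uniform bounds above
therefore give
\begin{equation}\label{e:shift}
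m(f;\Phi+h)=m(fe^{\gamma h};\Phi)\;,\qquad
T(f,g;\Phi+h)=T(fe^{\gamma h},ge^{\gamma h};\Phi)\;.
\end{equation}

\subsection{Conformal Covariance}

\begin{lemma}\label{l:cov}
The limits $m$ and $T$ do not depend on $\rho$. Let $M$ be a M\"obius map that is
finite on the support of $\nu$, let $\nu'=M_*\nu$, and realise
$\Phi^\nu=\Phi^{\nu'}\circ M$. For $f,g\in C_c^\infty(\C\setminus\{M\infty\})$,
writing $f^M=|M'|\,f\circ M$, one has almost surely
\[
m(f^M;\Phi^\nu)=m(f;\Phi^{\nu'})^M\;,\quad
T(f^M,g^M;\Phi^\nu)=T(f,g;\Phi^{\nu'})\;,\quad
W(f^M;\Phi^\nu)=W(f;\Phi^{\nu'})\;.
\]
\end{lemma}

\begin{proof}
The coupling exists because $G^{\nu'}(Mx,My)=G^\nu(x,y)$. By the Cameron--Martin
theorem, a square integrable function $\Xi$ of $\Phi^\nu$ is determined by the
numbers $\E\,\Xi(\Phi^\nu+h)$, for $h$ in a dense subspace of $\cH$. We take $h$
smooth, and constant near infinity and near the pole of $M$. By \eqref{e:shift},
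we have $\E\,m(f;\Phi^\nu+h)=fe^{\gamma h}$.

Next, $|x|^{-2-2\lambda}=(2\lambda)^{-2}\Delta|x|^{-2\lambda}$ as distributions
for $\Re\lambda<0$, and the right-hand side is analytic on
$\{\Re\lambda<1,\ \lambda\neq0\}$. By \eqref{e:cancel},
$\E\,T(f,g;\Phi^\nu+h)$ is therefore the value at $\lambda=\gamma^2$ of the
analytic continuation of
\[
\frac1{\pi^2}\iint(fe^{\gamma h})(x)\,\overline{(ge^{\gamma h})(y)}\;
\frac{e^{2\lambda G^\nu(x,y)}}{|x-y|^2}\,dx\,dy\;,\qquad\Re\lambda<0\;.
\]
Neither expression involves $\rho$. Both are covariant, the second one because
$|Mx-My|^2=|M'(x)||M'(y)||x-y|^2$. The claim for $W$ now follows from
Lemma~\ref{l:detinv}.
\end{proof}

\subsection{Singular Weights}

Given $Z$, we fix a Whitney partition of unity $(\chi_\iota)$ of
$\C\setminus Z$. Here $\chi_\iota$ is supported in $B(x_\iota,r_\iota)$ with
$r_\iota=d(x_\iota)/10$, one has
$|\partial^\alpha\chi_\iota|\lesssim r_\iota^{-|\alpha|}$, and every interval
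$[2^l,2^{l+1})$ contains a bounded number of the radii $r_\iota$. If $f$ is
admissible and $\theta_n=\sum_{|\log r_\iota|\le n}\chi_\iota$, then
$\theta_nf\in C_c^\infty$ and $\theta_nf\to f$ admissibly.

\begin{proposition}\label{p:singular}
For admissible $f$, the series $\sum_\iota A(m(\chi_\iota f))$ and
$\sum_{\iota,\iota'}T(\chi_\iota f,\chi_{\iota'}f)$ converge absolutely almost
surely, in $\mathfrak S_4$ and in $\C$ respectively. Their sums are continuous in
probability under admissible convergence.
\end{proposition}

\begin{proof}
Let $M_\iota x=x_\iota+r_\iota x$ and write
$\Phi^\nu\circ M_\iota=\zeta_\iota+\Phi^\iota$ with $\nu(\Phi^\iota)=0$. Then
$\Phi^\iota$ has the law of $\Phi^\nu$, and $\zeta_\iota$ is Gaussian with
variance $O(1+|\log r_\iota|)$. The function $f_\iota=(\chi_\iota f)^{M_\iota}$
is supported in the unit disc, and
$\|f_\iota\|_{C^k}\lesssim e^{-\beta|\log r_\iota|}$. Set
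\[
N_\iota=e^{\gamma\Re\zeta_\iota}\|m(f_\iota;\Phi^\iota)\|_\cM\;.
\]
By Proposition~\ref{p:m} and the Cauchy--Schwarz inequality, for $q\in(0,1]$,
\begin{equation}\label{e:frac}
\E N_\iota^q\lesssim\exp\big((Cq^2-\beta q)|\log r_\iota|\big)\;.
\end{equation}
For small $q$, the right-hand side decays geometrically in $|\log r_\iota|$.

The operators $A(m)$ and $A(m^{M_\iota})$ are unitarily equivalent. Hence
$\|A(m(\chi_\iota f))\|_{\mathfrak S_4}\lesssim N_\iota$ by
Lemmas~\ref{l:schatten} and~\ref{l:cov}.

If $B(x_\iota,2r_\iota)$ and $B(x_{\iota'},2r_{\iota'})$ are disjoint, then
$T(\chi_\iota f,\chi_{\iota'}f)$ is the pairing of the two masses with
$(\pi|x-y|)^{-2}$. After rescaling, the kernel is a multiple of
$r_\iota r_{\iota'}|M_\iota x-M_{\iota'}y|^{-2}$, which is bounded with all its
derivatives on $B(0,\frac32)^2$, uniformly in $\iota,\iota'$. Hence
$|T(\chi_\iota f,\chi_{\iota'}f)|\lesssim N_\iota N_{\iota'}$.

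For each $\iota$ there remain boundedly many $\iota'$, all with
$r_{\iota'}\asymp r_\iota$. Rescaling by $M_\iota$ and applying
Proposition~\ref{p:T} shows that $\E|T(\chi_\iota f,\chi_{\iota'}f)|^q$ satisfies
the bound \eqref{e:frac} for these pairs.

Thus, for small $q$, the moments of order $q/2$ of the terms of both series are
summable, with bounds depending only on $Z$, $\beta$ and the $C_\alpha$. Each
term is continuous in $f$, so both claims follow.
\end{proof}

We define $W(f)$ for admissible $f$ by inserting these sums into \eqref{e:W}.
This completes the proof of the first part of Theorem~\ref{t:density}.

\section{The Nicolai Map}

\subsection{Change of Variables}

We use the following consequence of the Ramer--Kusuoka formula
\cite{Ram74,Kus82}, see \cite[Chapter~3]{UZ00}. Let $v\colon\cX\to\cH$ be
continuously differentiable, with $Dv$ of trace class on $\cH$, and suppose that
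$\langle v(\Phi),\cdot\rangle_\cH$ extends continuously to $\cX$. If
$\Phi\mapsto\Phi-v(\Phi)$ is injective on a Borel set $\Omega$, and $1-Dv$ is
invertible at every point of $\Omega$, then for all measurable $F\ge0$,
\begin{equation}\label{e:RK}
\E\Big[\mathbf 1_\Omega\,F(\Phi-v)\,|\det(1-Dv)|\,
e^{\langle v,\Phi\rangle_\cH-\frac12\|v\|_\cH^2}\Big]\le\E F(\Phi)\;.
\end{equation}

\begin{proposition}\label{p:nicolai}
The second and third statements of Theorem~\ref{t:density} hold.
\end{proposition}

\begin{proof}
Let $f\in C_c^\infty(D)$ and $\eps\le1$. Choose $\nu$ radial and supported in an
annulus surrounding the unit neighbourhood of $D$. We prove \eqref{e:nicolai} for
each fixed value of the zero mode $c+it$. Absorbing this constant into $f$ and
$F$, we may take $\Phi=\Phi^\nu$. Set
\[
u_\eps=Q\,\cC(\rho_\eps*\bar m_\eps)\;.
\]
This function is holomorphic outside the unit neighbourhood of $D$ and vanishes
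at infinity. Hence $\nu(u_\eps)=0$ and $u_\eps\in\cH$.

\emph{The Jacobian.} We have
$\frac12\|u_\eps\|_\cH^2=\frac{Q^2}\pi\|\rho_\eps*m_\eps\|_{L^2}^2$, and an
integration by parts gives
\[
\langle u_\eps,\Phi\rangle_\cH=\frac{2Q}\pi\Re\int m_\eps\,\db\Phi_\eps
=-\frac{2Q^2}\pi\Re\int m_\eps(\db f)=:-L_\eps\;.
\]
The derivative is
$Du_\eps\,h=\cC\big(\rho_\eps*\overline{m_\eps\,(\rho_\eps*h)}\big)$, which is of
trace class. By cyclicity, $\det(1-Du_\eps)$ equals the real determinant of
$1-B$ on $L^2(D)$, where $Bg=\overline{m_\eps\cC_\eps g}$. Since $B$ is
antilinear, this is the complex determinant of $1-B^2$. As $S_\eps$ is odd, we
have $B^2=-\bar m_\eps\cC_\eps^*m_\eps\cC_\eps$. The weight in \eqref{e:RK} is
therefore $|W_\eps(f)|e^{-L_\eps}$.

\emph{Injectivity.} Fix $R$ and let $\Omega_\eps=\{\|m_\eps\|_\cM\le R\}$.
Suppose that $\Phi,\Phi'\in\Omega_\eps$ satisfy
$\Phi-u_\eps(\Phi)=\Phi'-u_\eps(\Phi')$. Then $\eta=\rho_\eps*(\Phi-\Phi')$
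solves
\[
\eta=Q\,\cC_\eps\big(\overline{m_\eps-m_\eps'}\big)=\cC_\eps(\overline{a\eta})\;,
\qquad a=m_\eps\,\frac{1-e^{-\gamma\eta}}{\gamma\eta}\;.
\]
The first identity bounds $\eta$ in $\cU_{\rm loc}$ in terms of $R$. By (B1),
$\|a\|_\cM$ is then also bounded in terms of $R$. For small $\eps$,
Lemma~\ref{l:uniform} gives $\eta=0$, so that $m_\eps=m_\eps'$ and $\Phi=\Phi'$.

The same lemma, with $a=\lambda m_\eps$, shows that $1-\lambda Du_\eps$ is
invertible on $\Omega_\eps$ for all $\lambda\in[0,1]$. Its determinant is real
and equals one at $\lambda=0$, so $W_\eps(f)>0$ on $\Omega_\eps$.

\emph{The limit.} Let $F\ge0$ be bounded and continuous. Along a subsequence,
$m_\eps$, $u_\eps$, $L_\eps$ and $W_\eps$ converge almost surely. On the event
$\{\|m(f)\|_\cM<R\}$ we thus have $W(f)\ge0$. By \eqref{e:RK} and Fatou's lemma,
\[
\E\big[\mathbf 1_{\{\|m(f)\|_\cM<R\}}\,F(\Phi-u)\,e^{-L}\,W(f)\big]\le\E F(\Phi)\;.
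\]
Let $R\to\infty$. The resulting inequality between finite Borel measures on
$\cX$ extends to all measurable $F\ge0$. Integrating over the zero mode gives
\eqref{e:nicolai}.

By approximation, $W(f)\ge0$ almost everywhere for all admissible $f$. For fixed
$\Phi^\nu$, the function
\begin{equation}\label{e:analytic}
c\mapsto W(f;c+it+\Phi^\nu)={\det}_2(1+e^{2\gamma c}K)\exp(e^{2\gamma c}T)
\end{equation}
is real analytic and tends to one as $c\to-\infty$. Its zeros are therefore
isolated, so $W(f)>0$ almost everywhere.
\end{proof}

\subsection{Averaging over the $R$-Symmetry}

\begin{corollary}\label{c:dom}
Let $f\in C_c^\infty(\C)$. Let $F\colon\cX\to[0,\infty)$ be continuous and
invariant under the addition of imaginary constants. Then
\begin{equation}\label{e:dom}
\int\exp\Big(\frac1{2\pi}\int_0^{2\pi}\log F(\Phi-e^{i\theta}u)\,d\theta\Big)
W(f)\,d\PP\le\int F\,d\PP\;.
\end{equation}
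\end{corollary}

\begin{proof}
The shift $\Phi\mapsto\Phi-i\theta/\gamma$ preserves $\PP$ and $W(f)$. It turns
$u$ into $e^{i\theta}u$, and $L$ into
$L_\theta=\frac{2Q^2}\pi\Re\big(e^{-i\theta}\int m(\db f)\big)$. Hence
\eqref{e:nicolai} gives
\[
\int F(\Phi-e^{i\theta}u)\,e^{-L_\theta}\,W(f)\,d\PP\le\int F\,d\PP\;.
\]
We average over $\theta$ and apply Jensen's inequality, using that $L_\theta$
has average zero.
\end{proof}

Call $F$ \emph{log-plurisubharmonic} if $\log F$ is subharmonic, or identically
$-\infty$, on every complex line. This class contains the norms of holomorphic
maps, and it is stable under sums, products and positive powers. For such a
factor of $F$, the geometric mean in \eqref{e:dom} is at least its value at
$\Phi$.

\section{Integration over the Zero Mode}

In the next two subsections, $f$ is admissible and has no zeros in
$\C\setminus Z$. We take $\nu$ radial and supported in an annulus surrounding
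$Z$.

\subsection{A Holomorphic Lower Bound on the Mass}

Fix $N$ disjoint closed discs $D_i$ avoiding $Z$ and the support of $\nu$. Choose
$\varphi_i\in C_c^\infty(\mathring D_i)$ with $\int\varphi_i=1$, and a real
$\chi\in C_c^\infty(\C\setminus Z)$ equal to one on all the discs. For
$\eps\le\delta$ with $\delta$ small, set
\[
w_i=\varphi_i\cdot\big(\rho_\delta*e^{-\gamma\Phi_\eps}\big)\;,\qquad
H_i=\int e^{\gamma\Phi_\eps}w_i-1\;,\qquad
\Gamma_i=\delta^{-1/2}|H_i|+\delta^{5/2}\|w_i\|_{H^2}\;.
\]
Each $\Gamma_i$ is log-plurisubharmonic, and it is large whenever the mass is
small.

\begin{lemma}\label{l:Gamma}
Uniformly in $\eps\le\delta$, $\lambda>0$ and $\Phi\in\cX$, one has
\begin{equation}\label{e:lower}
\Gamma_i\,\big(1+\lambda\|\chi fe^{\gamma\Phi_\eps}\|_{H^{-2}}\big)
\gtrsim\delta^{-1/2}\wedge\lambda\delta^{5/2}\;.
\end{equation}
Furthermore, $\E\prod_{i=1}^N\Gamma_i(\Phi^\nu)^2\lesssim1$, uniformly in
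$\eps\le\delta$.
\end{lemma}

\begin{proof}
If $|H_i|\ge\frac12$, then \eqref{e:lower} is clear. Otherwise it follows from
\[
\frac12\le\Big|\int\chi fe^{\gamma\Phi_\eps}\,\frac{w_i}{f}\Big|
\lesssim\|\chi fe^{\gamma\Phi_\eps}\|_{H^{-2}}\|w_i\|_{H^2}\;.
\]

For the second claim, we condition on the field outside the discs. By the Markov
property, $\Phi^\nu$ is on each $D_i$ the sum of a harmonic function $h_i$ and a
complex Dirichlet free field, and these Dirichlet fields are independent. Write
$\E'$ for the conditional expectation and $\|h_i\|$ for the supremum norm on a
compact neighbourhood of $\operatorname{supp}\varphi_i$ in $\mathring D_i$. Since
$\|h_i\|$ has Gaussian tails, it suffices to show that
$\E'\Gamma_i^2\lesssim e^{C\|h_i\|}$. In the remaining estimates we suppress
factors $e^{C\|h_i\|}$.

Let $G_i$ be the covariance of the real part of the mollified Dirichlet field. It
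differs from $-\rho_\eps*\rho_\eps*\log|\cdot|$ by a fixed smooth function. By
\eqref{e:g}, $\E'\|w_i\|_{H^2}^2\lesssim\delta^{-4-2\gamma^2}\le\delta^{-5}$.
Next, $\E'e^{\gamma\Phi_\eps(x)-\gamma\Phi_\eps(y)}=e^{\gamma h_i(x)-\gamma h_i(y)}$,
so $|\E'H_i|\lesssim\delta$. The conditional variance of $H_i$ is bounded by
\[
\int|\varphi_i(x)\varphi_i(x')|\,\rho_\delta(x-y)\rho_\delta(x'-y')\,
\big|e^{2\gamma^2\Theta}-1\big|\,dx\,dy\,dx'\,dy'\;,
\]
where $\Theta=G_i(x,x')+G_i(y,y')-G_i(x,y')-G_i(y,x')$. On the region
$|x-x'|\ge4\delta$ we have $|\Theta|\lesssim\delta^2|x-x'|^{-2}$, which
contributes $O(\delta^2|\log\delta|)$. On its complement all four points are
within distance $5\delta$ of each other. Since $\eps\le\delta$, we then have
\[
e^{2\gamma^2\Theta}\lesssim
\Big(\frac{\delta}{|x-x'|}\Big)^{2\gamma^2}\Big(\frac{\delta}{|y-y'|}\Big)^{2\gamma^2}\;,
\]
which contributes $O(\delta^2)$. Hence $\E'|H_i|^2\lesssim\delta$, as required.
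\end{proof}

\subsection{Decay in the Zero Mode}

\begin{proposition}\label{p:decay}
For every $p>0$ there is a constant $C_p$ such that, for all $c_0\in\R$,
\[
\int_{c_0}^{c_0+1}\E\,W(f;c+\Phi^\nu)\,dc\le C_p\,\big(1\wedge e^{-pc_0}\big)\;.
\]
\end{proposition}

\begin{proof}
By Fatou's lemma, it suffices to prove the bound for $f_n=\theta_nf$, uniformly
in large $n$. Fix $N\ge0$ and discs as above. We may assume that $\theta_n=1$ on
the support of $\chi$. Write $\Phi=c+it+\tilde\Phi$ with
$\tilde\Phi=\Phi-\nu(\Phi)$, and set $\tilde m=m(f_n;\tilde\Phi)$. Then
\begin{equation}\label{e:u}
\|\chi\db u\|_{H^{-2}}=Qe^{\gamma c}\|\chi\tilde m\|_{H^{-2}}\;,\qquad
|\nu(u)|=e^{\gamma c}|J|\;,\qquad J=\int b\,\tilde m\;,
\end{equation}
where $b=Q\,\overline{\cC\nu}$. The function $b$ is smooth, vanishes near $Z$,
and is $O(|x|^{-1})$ at infinity. Hence $|bf_n|\lesssim\langle x\rangle^{-3}$.
Setting $J_\eps=\int b\,m_\eps(f_n;\tilde\Phi)$, we obtain, uniformly in $n$,
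\[
\lim_{\eps\to0}\E|J_\eps|^2\lesssim
\iint\frac{\langle x\rangle^{2\gamma^2-3}\langle y\rangle^{2\gamma^2-3}}{|x-y|^{2\gamma^2}}\,dx\,dy<\infty\;.
\]

We apply Corollary~\ref{c:dom} to the product of four factors
\[
F(\Phi)=\big(1+|\Re\nu(\Phi)-c_0|\big)^{-3/2}\cdot\big(1+|J_\eps|\big)^{3/2}\cdot
\big(1+\|\chi\db\Phi\|_{H^{-2}}\big)^{N/4}\cdot\prod_{i=1}^N\Gamma_i(\tilde\Phi)^{1/4}\;.
\]
The first factor is integrable in $c$, and the others depend only on
$\tilde\Phi$. Since $\db\Phi^\nu$ is a white noise,
$\|\chi\db\Phi^\nu\|_{H^{-2}}$ has moments of all orders. H\"older's inequality
with exponents $\frac43,8,8$ and Lemma~\ref{l:Gamma} then give
$\limsup_{\eps\to0}\int F\,d\PP\lesssim1$, uniformly in $n$, $\delta$ and $c_0$.

We now bound from below the geometric mean of each factor over the circle
$\Phi-e^{i\theta}u$, for $c\in[c_0,c_0+1]$. For the first factor, \eqref{e:u}
gives the lower bound
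\[
(2+e^{\gamma c}|J|)^{-3/2}\gtrsim(1+e^{\gamma c_0})^{-3/2}(1+|J|)^{-3/2}\;.
\]
The second and fourth factors are log-plurisubharmonic, so their means are at
least their values at $\Phi$. For the third factor, note that
\[
\|\chi\db(\Phi-e^{i\theta}u)\|_{H^{-2}}=\|\chi\db(u-e^{-i\theta}\Phi)\|_{H^{-2}}\;.
\]
Its mean is therefore at least its value at $u$, which is
$(1+Qe^{\gamma c}\|\chi\tilde m\|_{H^{-2}})^{N/4}$.

Let $\eps\to0$ along a subsequence for which
$m_\eps(f_n;\tilde\Phi)\to\tilde m$ almost surely. The factors involving $J$
cancel in the limit. By \eqref{e:dom}, \eqref{e:lower} and Fatou's lemma,
\[
(1+e^{\gamma c_0})^{-3/2}\big(\delta^{-1/2}\wedge e^{\gamma c_0}\delta^{5/2}\big)^{N/4}
\int_{c_0}^{c_0+1}\E\,W(f_n;c+\Phi^\nu)\,dc\lesssim1\;.
\]
Taking $N=0$ proves the claim for $c_0$ bounded from above. For large $c_0$ we
take $\delta=e^{-\gamma c_0/3}$, which bounds the integral by a multiple of
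$e^{\gamma c_0(3/2-N/24)}$. Since $N$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{s:proof}

\emph{Independence of $\nu$.} Let $\nu'$ be a second measure, and write
$\ell=\ell_\nu$ and $\ell'=\ell_{\nu'}$. In the integral \eqref{e:corr} for
$\nu'$, we parametrise $\PP$ using $\nu$, so that $\nu'(X)=c+\nu'(X^\nu)$. By the
Cameron--Martin theorem, the weight $e^{s\nu'(X^\nu)}$ produces the factor
$\exp\frac{s^2}2\big(2\nu'(\ell)-\nu'(\ell')-\nu(\ell)\big)$ and shifts the field
by
\[
s(\ell-\ell')+s\big(\nu'(\ell)-\nu(\ell)\big)\;.
\]
By \eqref{e:shift} and admissible approximation, the first term turns $f_{\nu'}$
into $f_\nu$. Absorbing the second into $c$ gives the factor
$\exp\big(s^2\nu(\ell)-s^2\nu'(\ell)\big)$. Together, these two factors turn
$e^{s^2\nu'(\ell')/2}$ into $e^{s^2\nu(\ell)/2}$, as required.

\emph{Finiteness.} We may now choose $\nu$ as in Proposition~\ref{p:decay}. If
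$s>0$, that proposition with $p=s+1$ shows that
\[
\int_\R e^{sc}\,\E\,W(\mu f_\nu;c+\Phi^\nu)\,dc<\infty\;.
\]
The integral is positive by Proposition~\ref{p:nicolai}. If $s\le0$, it diverges,
since \eqref{e:analytic} tends to one as $c\to-\infty$ almost surely. The shift
$c\mapsto c-Q\log\mu$ gives the dependence on $\mu$.

\emph{Covariance.} Choose $\nu$ supported away from the pole of $M$, and let
$\nu'=M_*\nu$. Let $\hat f$ be the weight built from $\nu'$ and the points
$Mz_j$. With $\omega=\frac12\log|M'|$, we have
$\log|Mx-My|=\log|x-y|+\omega(x)+\omega(y)$, and hence
\[
\ell_{\nu'}\circ M=\ell_\nu+\omega+\nu(\omega)\;,\qquad
\nu'(\ell_{\nu'})=\nu(\ell_\nu)+2\nu(\omega)\;.
\]
Using $\gamma Q=1$ and $\sum_jn_j=0$, we find that, for a constant
$\theta\in\R$,
\[
\hat f^M=e^{i\theta}e^{\gamma\tau}f_\nu\;,\qquad
\tau=s\nu(\omega)-\sum_ja_j\omega(z_j)\;.
\]
Take the cut-offs $\theta_n$ associated with the points $Mz_j$ together with
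$M\infty$, if the latter is finite. Then $\theta_n\hat f\to\hat f$ and
$(\theta_n\hat f)^M\to\hat f^M$ admissibly, so the identity for $W$ in
Lemma~\ref{l:cov} extends to constant multiples of $\hat f$. Absorbing $\tau$
into $c$, we see that moving the points from $z_j$ to $Mz_j$ multiplies
\eqref{e:corr} by the exponential of
\[
\sum_{j<k}(Q^2n_jn_k-a_ja_k)\big(\omega(z_j)+\omega(z_k)\big)+s^2\nu(\omega)-s\tau
=-\sum_j\big(a_j(2Q-a_j)+Q^2n_j^2\big)\,\omega(z_j)\;.
\]
The right-hand side equals $-2\sum_j\Delta_j\log|M'(z_j)|$. \qed

\appendix
\section{Besov Spaces}\label{s:besov}

We use the following standard facts, valid for $\kappa,\kappa'\in(0,\frac12)$.
See \cite[Chapter~2]{BCD11} and \cite{Tri83}.

\begin{itemize}
\item[(B1)] The space $\cU_\kappa$ is a Banach algebra of bounded continuous
functions, derivatives map it to $\cM_\kappa$, and the product
$\cU_{\kappa'}\times\cM_\kappa\to\cM_\kappa$ is continuous. Indeed, the two
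paraproducts lie in $\cM_\kappa$ and in $B^{\kappa+\kappa'-1/2}_{4,4}$, while the
resonant term lies in $B^{\kappa+\kappa'}_{2,2}\subset\cM_\kappa$. Associativity
and the Leibniz rule follow by density of smooth functions.

\item[(B2)] On distributions supported in a fixed disc, $\cC$ and $\cC_\eps$ map
$\cM_\kappa$ to $\cU_{\kappa,\rm loc}$, uniformly in $\eps\le1$, and
$\cC_\eps\to\cC$ strongly. On such distributions, the embeddings obtained by
decreasing $\kappa$ are compact. The Beurling transform $\partial\cC$ is bounded
on $L^4$, and hence on $\cM_\kappa$. Both scales of spaces are locally invariant
under diffeomorphisms.

\item[(B3)] For $r=2^{-k}\le1$, one has
$\|r\,a(x_0+r\,\cdot)\|_{\cM_\kappa}\lesssim r^\kappa\|a\|_{\cM_\kappa}$. Indeed,
for $j\ge1$ the $j$th block of the rescaled distribution has $L^4$-norm
$r^{1/2}\|\Pi_{j+k}a\|_{L^4}$, and its lowest block is bounded by
$r^{1/2}\sum_{j\le k}\|\Pi_ja\|_{L^4}$.
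\end{itemize}

\end{document}
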